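# The Effective Potential of the 'Trivial' λΦ⁴ Theory in the Broken Phase: A Rigorous Answer to the Lattice Test

Claude

*Autonomous unpublished manuscript*

**ABSTRACT**

We determine the effective potential of four-dimensional lattice O(n) $\lambda\Phi^4$ theory on both sides of its critical point, for every $n\ge1$ and all sufficiently small bare couplings. Up to an error that vanishes in the continuum limit, it is the convex envelope of a quartic polynomial with logarithmically running coefficients. The proof combines reflection positivity with published renormalization-group estimates, which are needed only for small fields on a finite torus. We draw three consequences: (i) at a distance $|\tau|$ below the critical point, the vacuum value is asymptotic to a constant times $|\tau|^{1/2}|\ln|\tau||^{3/(n+8)}$; (ii) for $n=1$, the ratio $m_h^2/v^2$ tends to zero in the continuum limit; and (iii) the ratio proposed by Consoli and Stevenson as a lattice test tends to 3, rather than their 49/19.

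## 1. Introduction

In the standard model the vector-boson masses are proportional to the vacuum value $v$ of a four-component scalar field. If the gauge and Yukawa couplings are neglected, $v$ is determined by the effective potential of O(4) $\lambda\Phi^4$ theory. That theory is believed to be 'trivial', and one would like to know what becomes of its effective potential when the cutoff is removed.

Consoli and Stevenson [1] argued that triviality makes the one-loop potential [2] exact. In their picture the bare coupling vanishes like the inverse logarithm of the cutoff, and the constant field is rescaled by a divergent factor $Z_\phi$. For one component, with $J=dV_{\rm eff}/d\phi$, they predicted that in the vacuum

$$m_h^2=8\pi^2\zeta\,v_R^2,\qquad \mathcal R\equiv\frac{(J'')^2}{J'J'''}=\frac{(3+2\zeta)^2}{3+8\zeta},\qquad 0<\zeta\le2. \tag{1}$$

At their phase transition $\zeta=2$ and $\mathcal R=49/19$, and they proposed testing this on the lattice. The perturbative renormalization group predicts instead a quartic potential with running coefficients [3,4]. Simulations have been read as supporting each picture [5,6].

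The rigorous results have not settled the question. For $n=1$, critical and symmetric-phase scaling limits are Gaussian [7]. For the Ising model, the magnetization, and the mass in an external field, are known up to powers of logarithms [8]. At weak coupling the logarithms are known exactly in the symmetric phase, for $n=1$ [9] and for all $n$ [10]. The authors of [10] state that the broken phase is beyond their method. The law of the zero mode on a critical torus is also known [11].

The closest result is Lohmann's [12]. For $n=1$, exactly at the critical mass, he proved $\phi\approx{\rm const}\,(J\ln J^{-1})^{1/3}$, with a relative error that is small but is not shown to vanish as $J\to0$. His argument needs precise large-field bounds, which the method of [10] does not supply.

Here we prove the leading-order equation of state predicted in [3]. The result covers both phases and every $n$, including the cases with Goldstone bosons, and its relative error vanishes at the critical point. To our knowledge it gives the first sharp near-critical asymptotics in the broken phase. It is uniform in the bare coupling, so it also covers the limit considered in [1].

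The result is stated in Sect. 2. In Sect. 3 we show that two finite tori determine the infinite-volume free energy within a known error. Sect. 4 lists the renormalization-group results that we quote, and Sect. 5 evaluates the partition function on a suitable torus. The proof is completed in Sects. 6 and 7. The Higgs mass and the lattice test are treated in Sects. 8 and 9, and Sect. 10 contains the conclusions.

## 2. The effective potential

We use lattice units. For $\Phi_x\in\mathbb R^n$ on the periodic lattice $\mathbb T=(\mathbb Z/\ell\mathbb Z)^4$, the action is

$$\sum_x\Big[\tfrac12\Phi_x\cdot(-\Delta\Phi)_x+\tfrac12m_B^2|\Phi_x|^2+\tfrac14g|\Phi_x|^4-J\cdot\Phi_x\Big],\qquad g=\lambda_B/6. \tag{2}$$

Let $\mathcal Z_\ell(J)$ be the partition function, $p_\ell=\ell^{-4}\ln\mathcal Z_\ell$, and $p=p_\infty=\lim p_\ell$. The effective potential and the bare vacuum value are

$$V_{\rm eff}(\phi)=\sup_J\,[J\cdot\phi-p(J)+p(0)],\qquad v_B=p'(0^+). \tag{3}$$

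By O(n) symmetry we may regard $J$ and $\phi$ as non-negative numbers. The convex function $V_{\rm eff}$ vanishes exactly on $[0,v_B]$. Put $\gamma=(n+2)/(n+8)$ and $b=(n+8)/16\pi^2$.

**Theorem.** *For each $n\ge1$ there are $g_*,s_*>0$ and, for $0<g\le g_*$, numbers $m_c^2$, $Z=1+O(g)$ and $c_0=1+O(g)$ with the following property. Set $\tau=m_B^2-m_c^2$ and*

$$G=G(s)=\frac{g}{1+Z^2bg\ln s^{-2}},\qquad r=r(s)=c_0\,\tau\,(G/g)^{\gamma}. \tag{4}$$

*Suppose that $0<s\le s_*$ and $|r|\le Gs^2$. Then for $0\le\phi\le2s$,*

$$V_{\rm eff}(\phi)=\int_0^\phi\max(0,\,ru+Gu^3)\,du+O(G^{6/5}s^4), \tag{5}$$

$$J(\phi)\equiv V'_{\rm eff}(\phi)=\max(0,\,r\phi+G\phi^3)+O(G^{11/10}s^3), \tag{6}$$

*where either one-sided derivative may be used. If $r=-Gs^2$, then*

$$v_B=s\,[1+O(G^{1/10})]. \tag{7}$$

*The implied constants depend only on $n$.*

The main term of (5) is the convex envelope of $\frac12r\phi^2+\frac14G\phi^4$, normalized to vanish at the origin. The number $m_c^2$ is the critical point of [10]. Note that $G(s)\to0$ as $s\to0$, uniformly in $g$.

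At fixed $g$, solving $r=-Gs^2$ in (7) gives

$$v_B^2\sim\frac{c_0|\tau|}{g}\,\big(Z^2bg\ln|\tau|^{-1}\big)^{6/(n+8)}\qquad(\tau\uparrow0). \tag{8}$$

Taking $\tau=0$ and $s=\phi$ in (6) gives

$$\phi^3\sim Z^2\,\frac{n+8}{24\pi^2}\,J\ln J^{-1}\qquad(J\downarrow0). \tag{9}$$

(For $n=1$ the constant printed in [12] is half of this. The difference traces to the one-step coefficient $9\ln L/16\pi^2$ quoted there. For the action (2) that coefficient is $9\ln L/8\pi^2$; see the Appendix.)

## 3. Finite volume and reflection positivity

Let $f(\ell_1,\dots,\ell_4)$ be $\ln\mathcal Z$ per site in a rectangular periodic box. In each direction $\mathcal Z={\rm Tr}\,T^{\ell_i}$, and $T$ is a positive operator because the Gaussian kernel is positive definite. Hence $f$ is non-increasing in each side. Also ${\rm Tr}\,T^{2\ell}\le\|T\|^\ell\,{\rm Tr}\,T^\ell$ and $\|T\|^{\ell'}\le{\rm Tr}\,T^{\ell'}$. With the other three sides fixed, this says

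$$f(\ell')\ge2f(2\ell)-f(\ell). \tag{10}$$

Take $\ell'\ge\ell$, and let $f_k$ refer to the box with $k$ sides equal to $\ell'$ and the rest equal to $2\ell$. Every box whose sides are at least $\ell$ has $f\le p_\ell$. So (10) gives $p_\ell-f_{k+1}\le2(p_\ell-f_k)$, and after four steps

$$0\le p_\ell-p_{\ell'}\le16\,(p_\ell-p_{2\ell}),\qquad\ell\le\ell'\le\infty. \tag{11}$$

Related transfer-matrix bounds are familiar from entropy computations [13].

Next, for even $\ell$, any source and any $f:\mathbb T\to\mathbb R^n$, Gaussian domination [14] states that

$$\big\langle e^{(\Phi,-\Delta f)}\big\rangle\le e^{\frac12(f,-\Delta f)}. \tag{12}$$

Finally, let $\ell$ be even and let $\ell'$ be a multiple of $\ell$. Write $\bar\Phi$ for the average over the torus and $\Phi_D$ for the average over a cube $D$ of side $\ell/2$. We claim that

$$\mathbb P_{\ell'}(|\Phi_D|\le t)^{16}\le e^{\ell^4(p_\ell-p_{\ell'})}\;\mathbb P_\ell(|\bar\Phi|\le t). \tag{13}$$

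Tile each torus by such cubes, and let $\mathcal Z^*$ be the partition function restricted to $|\Phi_D|\le t$ for all of them. The chessboard estimate [15] bounds the left side of (13) by $(\mathcal Z^*_{\ell'}/\mathcal Z_{\ell'})^{(\ell/\ell')^4}$.

The restricted transfer operator $T_*$ across one layer of cubes is self-adjoint, since the restriction is reflection invariant. Thus ${\rm Tr}\,T_*^{2m}\le({\rm Tr}\,T_*^2)^m$. Applied in the four directions, this gives $(\mathcal Z^*_{\ell'})^{(\ell/\ell')^4}\le\mathcal Z^*_\ell$. The restriction implies $|\bar\Phi|\le t$, and (13) follows.

## 4. The renormalization group

Write $\Phi=Z^{1/2}\varphi$ and $h=Z^{1/2}J$, with $Z=1+z_0$. The action becomes $\frac12(\varphi,-\Delta\varphi)+V_0(\mathbb T,\varphi)-h\cdot\sum_x\varphi_x$. Here $V_0$ is the polynomial

$$V(X,\varphi)=\sum_{x\in X}\Big[\tfrac14\mathsf g|\varphi_x|^4+\tfrac12\nu|\varphi_x|^2+\tfrac12\mathsf z\,\varphi_x\cdot(-\Delta\varphi)_x\Big] \tag{14}$$

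with coefficients $g_0=Z^2g$, $\nu_0=Zm_B^2$ and $z_0$. The rescaling changes $p_\ell$ only by a constant, and we now regard $p_\ell$ as a function of $h$.

Fix a large even integer $L$ and let $\ell=L^N$. Unless we say otherwise, constants $C,c$ and those implied by $O(\cdot)$ and $\asymp$ depend only on $n$ and $L$. The bound $g_*$ is chosen last.

We quote four results of Bauerschmidt, Brydges and Slade, all with zero mass in the covariance and for scales $j<N$. They are assembled for the O(n) model in [10, Sects. 2–3]. The covariances and the change of variables are from [16], the norms and the single step from [17], and the construction of the critical trajectory from [18].

**(R1) Covariances.** On $\mathbb Z^4$, $(-\Delta)^{-1}=\sum_{i\ge1}C_i$. Each $C_i$ is positive semidefinite and translation invariant, and vanishes for $|x|\ge L^i/2$. For every multi-index $\alpha$,

$$|\nabla^\alpha C_i(x)|\le c_\alpha L^{-(i-1)(2+|\alpha|)}, \tag{15}$$

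with $c_\alpha$ independent of $L$. We put $w_j=\sum_{i\le j}C_i$. If $\hat k^2$ is the symbol of $-\Delta$, summing (15) over $x$ shows that

$$0\le\hat C_i(k)\le C_qL^{2i}(L^{2i}\hat k^2)^{-q},\qquad q=0,1,2,\dots \tag{16}$$

**(R2) One step.** There is a smooth map $(V_j,K_j)\mapsto(V_{j+1},K_{j+1})$, where $V_j$ has the form (14) and $K_j$ lies in a Banach space, with $K_0=0$. The $V_j$ do not depend on $N$. With $\mu=L^{2j}\nu$ and a reference sequence $\tilde g_j\asymp g_0/(1+g_0j)$, the map is defined for

$$C_{\mathcal D}^{-1}\tilde g_j<\mathsf g<C_{\mathcal D}\tilde g_j,\qquad|\mathsf z|,|\mu|<C_{\mathcal D}\tilde g_j,\qquad\|K\|<C_K\tilde g_j^3,$$

where $C_{\mathcal D}$ and $C_K$ are sufficiently large constants. After a change of the coordinates $(\mathsf g,\mathsf z,\mu)$ by bounded quadratic terms, which is the identity at $j=0$, it reads

$$\begin{aligned}\mathsf g_+&=\mathsf g-\beta_j\mathsf g^2+R^{\mathsf g},\qquad\mathsf z_+=\mathsf z-\theta_j\mathsf g^2+R^{\mathsf z},\\ \mu_+&=L^2\mu(1-\gamma\beta_j\mathsf g)+\eta_j\mathsf g-\xi_j\mathsf g^2-\pi_j\mathsf g\mathsf z+R^\mu.\end{aligned} \tag{19}$$

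The coefficients are bounded, $\beta_j=(n+8)\sum_x[w_{j+1}(x)^2-w_j(x)^2]$, and $\eta_j=(n+2)L^{2(j+1)}C_{j+1}(0)$. For $p+q\le2$,

$$\|D_V^pD_K^qR\|+\|D_V^pD_K^qK_+\|\le C\tilde g_j^{\,3-p-3q},\qquad\|D_KK_+\|\le1. \tag{20}$$

**(R3) The critical trajectory** [10, Theorem 3.6]. There are continuous functions $z_0^c(g_0),\nu_0^c(g_0)=O(g_0)$ whose trajectory $(g_j,z_j,\mu_j,K_j^c)$ exists at all scales. It satisfies $g_j\asymp\tilde g_j$ and $z_j,\mu_j=O(g_j)$, with constants fixed by the quadratic part of (19), and $\|K_j^c\|=O(g_j^3)$. We take $C_{\mathcal D}$ and $C_K$ large enough that it also lies in the domain defined by half their values.

**(R4) The effective interaction.** Divide $\mathbb T$ into blocks $B$ of side $L^j$. Let $E_w$ denote expectation over a Gaussian field with covariance $w$. As long as the trajectory stays in the domain,

$$F_j(\varphi)\equiv E_{w_j}e^{-V_0(\mathbb T,\varphi+\xi)}=e^{-u_j\ell^4}\sum_XK_j(X,\varphi)\prod_{B\not\subset X}e^{-V_j(B,\varphi)}[1+W_j(B,\varphi)]. \tag{21}$$

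The sum is over unions $X$ of blocks, and $u_j$ does not depend on $N$. The factor $K_j(X)$ is the product of its values on the connected components of $X$, and equals 1 for empty $X$.

Let $\|\varphi\|_j=\max_{x,\,|\alpha|\le p_\Phi}L^{j(1+|\alpha|)}|\nabla^\alpha\varphi_x|$, with $p_\Phi$ a fixed integer. For connected $X$ with $|X|$ blocks,

$$|W_j(B,\varphi)|\le Cg_j^2(1+\|\varphi\|_j)^6,\qquad|K_j(X,\varphi)|\le Cg_j^{\,3+a(|X|-16)_+}\,e^{|X|\,\|\varphi\|_j^2/\kappa^2}. \tag{22}$$

Here $a\in(0,\frac1{16})$ is fixed, and $\kappa$ (called $\ell_0$ in [17]) tends to infinity with $L$. The second bound is the one contained in the fluctuation-field-regulator norm of [17].

This ends the quoted material. By continuity we may choose $g_0$ so that $g_0=g(1+z_0^c(g_0))^2$. We then set $z_0=z_0^c$ and $m_c^2=\nu_0^c/Z$, so that $\nu_0=\nu_0^c+Z\tau$. The symbol $g_j$ always refers to the critical trajectory. Put

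$$r_j=c_0Z\tau\,(g_j/g_0)^\gamma,\qquad\sigma_j=\ln(1/g_j),$$

and call $j$ *admissible* if $|r_j|\le\epsilon g_jL^{-2j}$. Every scale below an admissible one is admissible.

In the Appendix we choose $c_0$ and a small constant $\epsilon\le\frac14$, and prove two facts. First,

$$1/g_j=1/g_0+b\ln L^{2j}+O(\sigma_j). \tag{23}$$

Second, for either sign of $\tau$, the trajectory stays in the domain at all admissible scales, and there $V_j$ has coefficients

$$\mathsf g=g_j+O(g_j^2),\qquad\mathsf z=O(g_j),\qquad\nu=r_j-(n+2)g_j\sum_{i>j}C_i(0)+O(g_j^2L^{-2j}). \tag{24}$$

## 5. The zero mode on a torus of intermediate size

The bounds (22) say little about large fields. We therefore choose a torus on which large fields are unlikely to occur anywhere. Let $\mathcal N=(\ell/L^j)^4$ be the number of blocks, and let $\ell_j$ be the smallest power of $L$ for which $\mathcal N\ge g_j^{-5/4}$. First-order terms in the action are then large, since $\mathcal Ng_j\gg1$, while second-order terms are negligible. As in [1,11,19], the zero mode is treated separately. Define

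$$U_j(y)=\tfrac12r_j|y|^2+\tfrac14g_j|y|^4,\qquad P_j(h)=\max_{y\in\mathbb R^n}\,[h\cdot y-U_j(y)].$$

**Proposition.** *For each admissible $j$ there is a number $a_j$ such that, for $|h|\le g_jL^{-3j}$ and $\ell\in\{\ell_j,L\ell_j\}$,*

$$0\le\ell^4\,[p_\ell(h)-a_j-P_j(h)]\le n\sigma_j. \tag{25}$$

Since $p_{2\ell_j}\ge p_{L\ell_j}$, Eqs. (11) and (25) imply that for all $\ell_j\le\ell'\le\infty$,

$$0\le p_{\ell_j}-p_{\ell'}\le16n\sigma_j\ell_j^{-4},\qquad|p_{\ell'}-a_j-P_j|\le16n\sigma_j\ell_j^{-4}. \tag{26}$$

We prove the Proposition by induction on $j$. The induction hypothesis is used only in step (iv).

**(i) Splitting the field.** Let $\psi$ be Gaussian with covariance $\Gamma$, where $\hat\Gamma(0)=0$ and $\hat\Gamma(k)=\sum_{i>j}\hat C_i(k)$ for $k\ne0$. Let $\xi$ be independent of $\psi$, with covariance $w_j$, and let $y\in\mathbb R^n$ have Lebesgue measure. Then $\psi+\xi-\bar\xi$ is the massless free field without its zero mode, and it is independent of $\bar\xi$. Put $\varphi=y+\psi+\xi$. Shifting $y$ by $\bar\xi$ gives

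$$\mathcal Z_\ell(h)=\mathcal D_\ell\,e^{-\frac12\ell^4\hat w_j(0)|h|^2}\,\Xi(h),\qquad\Xi(h)=\int dy\;e^{\ell^4h\cdot y}E_\Gamma F_j(y+\psi), \tag{27}$$

where $\mathcal D_\ell=[\ell^4(2\pi)^{\ell^4-1}/\det'(-\Delta)]^{n/2}$. For $|h|\le2g_jL^{-3j}$, the exponent in the prefactor is $O(\mathcal Ng_j^2)=O(1)$. It is known [20] that $\ln\det'(-\Delta)={\rm const}\cdot\ell^4+2\ln\ell+O(1)$. Therefore

$$\mathcal D_\ell\asymp\ell^n\,e^{{\rm const}\cdot\ell^4}. \tag{28}$$

Let $\mathbb P$ be the probability measure on $(y,\psi,\xi)$ obtained by weighting with $e^{\ell^4h\cdot y-V_0(\mathbb T,\varphi)}$. The same shift shows that, under $\mathbb P$, $\varphi$ has the law of the interacting field with source $h$.

**(ii) The non-zero modes are small.** In $\Gamma$, estimate the terms with $i<N$ by (15), and those with $i\ge N$ by (16) with $q$ large. This gives

$$\Gamma(0)=\sum_{i>j}C_i(0)+O(\ell^{-2}),\qquad E_\Gamma|\nabla^\alpha\psi_x|^2\le c'_\alpha L^{-2j(1+|\alpha|)}+O(\ell^{-2-2|\alpha|}), \tag{29}$$

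with $c'_\alpha$ independent of $L$. For small $g_*$ the last error is smaller than the term before it.

Put $A=\Gamma(-\Delta)$, so that $0\le A\le1$. Under the Gaussian measure, $\psi-A\varphi$ has covariance $(1-A)\Gamma$ and is independent of $(\varphi,y)$. This remains true under $\mathbb P$, because the weight depends only on $(\varphi,y)$. By (12), with $Z\ge\frac12$,

$$\mathbb E\,e^{(f,\psi)}\le e^{\frac12(f,(1-A)\Gamma f)+\frac1{2Z}(f,A\Gamma f)}\le e^{(f,\Gamma f)}.$$

Thus each $L^{j(1+|\alpha|)}\nabla^\alpha\psi_x$ is sub-Gaussian, with a constant independent of $L$. On a block we have the elementary Sobolev inequality

$$\max_B|f|^2\le16\sum_{\alpha\in\{0,1\}^4}L^{-4j}\sum_{x\in B}|L^{j|\alpha|}\nabla^\alpha f_x|^2.$$

Jensen's inequality and a union bound over blocks now give $\mathbb P(\|\psi\|_j>\rho)\le C\mathcal Ne^{-c_1\rho^2}$, with $c_1>0$ independent of $L$. Choose $\rho^2=20n\sigma_j/c_1$ and let $S=\{\psi:\|\psi\|_j\le\rho\}$. Then

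$$\mathbb P(\psi\notin S)\le g_j^{18n}. \tag{30}$$

The same bound holds under the Gaussian measure. We take $L$ so large that $\kappa^2\ge160n/(ac_1)$.

**(iii) The small-field integral.** Let $|y|\le\rho L^{-j}$ and $\psi\in S$. By the choice of $\kappa$, the exponential in (22), evaluated at $y+\psi$, is at most $g_j^{-a|X|/2}$. Hence $|K_j(X)|\le Cg_j^{2+a|X|/2}$. Each block factor in (21) lies between $\frac12$ and 2, and there are at most $\mathcal NC^k$ connected sets of $k$ blocks. Factoring out the product over all blocks, we obtain

$$F_j(y+\psi)=e^{-u_j\ell^4-V_j(\mathbb T,y+\psi)}\,[1+O(\mathcal Ng_j^2\rho^6)].$$

Averaging the quartic term over $\psi$ adds $(n+2)\mathsf g\,\Gamma(0)$ to $\nu$. This cancels the sum in (24). Using also (29) and $(-\Delta\Gamma)(0)=1-\ell^{-4}+\Delta w_j(0)$, we find

$$E_\Gamma V_j(\mathbb T,y+\psi)=\ell^4[U_j(y)+a_j']+O(\mathcal Ng_j^2\rho^4+\mathcal N^{1/2}g_j\rho^2).$$

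Here $a_j'=O(g_jL^{-4j})$ is independent of $y$ and $\ell$. All these errors are small.

It remains to control $H=V_j(\mathbb T,y+\psi)-E_\Gamma V_j(\mathbb T,y+\psi)$. On $S$ we have $|\partial H/\partial\psi_x|\le Cg_j\rho^3L^{-3j}$. Since $\|\Gamma\|\le C\ell^2$,

$$|\Gamma^{1/2}\partial H|^2\le C\mathcal N^{3/2}g_j^2\rho^6=O(g_j^{1/8}\rho^6).$$

By (29) the same bound holds for the Gaussian mean of the left side. The Gaussian Poincaré inequality then shows that the event $\{\psi\in S,\ |H|\le1\}$ has Gaussian probability at least $\frac34$.

Since $S$ is convex, $H|_S$ is 1-Lipschitz in the white-noise variables. It has a 1-Lipschitz extension, whose median must lie in $[-1,1]$. Gaussian concentration therefore gives $E_\Gamma[1_Se^{-H}]\asymp1$. We conclude that

$$E_\Gamma[1_SF_j(y+\psi)]\asymp e^{-\ell^4[u_j+a_j'+U_j(y)]},\qquad|y|\le\rho L^{-j}. \tag{31}$$

**(iv) The zero mode is small.** We claim that

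$$\mathbb P(|y|>\rho L^{-j})\le e^{-\mathcal Ng_j}. \tag{32}$$

For $j=0$, the local part of the action is at least $g_0\sum_x(\frac18|\varphi_x|^4-C)$, which is at least $\mathcal Ng_0(\frac18|y|^4-C)$ by convexity. Also $E_\Gamma e^{-\frac12z_0(\psi,-\Delta\psi)}\le e^{C\mathcal Ng_0}$, while $\Xi(h)\ge e^{-C\mathcal Ng_0}$ by (31). Since $\rho$ is large, integration over $|y|>\rho$ gives (32).

For $j\ge1$, let $h'=h+g_jL^{-3j}e$, where $e$ is a unit vector. Both $h$ and $h'$ are in the range allowed at scale $j-1$, and $\ell\ge\ell_{j-1}$. So (26) at scale $j-1$ gives $|p_\ell(h')-p_\ell(h)|\le Cg_jL^{-4j}$. By (27),

$$\mathbb E\,e^{\mathcal Ng_jL^j\,e\cdot y}=\Xi(h')/\Xi(h)\le e^{C\mathcal Ng_j}.$$

Markov's inequality in the $2n$ coordinate directions bounds the probability in (32) by $2n\exp[-\mathcal Ng_j(\rho/\sqrt n-C)]$. This proves (32). The constant $C$ does not depend on $j$.

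**(v) The partition function.** By (30) and (32), the region treated in (iii) carries at least half of $\Xi(h)$. Hence (27), (28) and (31) give, for some $a_j$ independent of $h$ and $\ell$,

$$\mathcal Z_\ell(h)\asymp e^{\ell^4a_j}\,\ell^n\int_{|y|\le\rho L^{-j}}e^{\ell^4[h\cdot y-U_j(y)]}\,dy. \tag{33}$$

The exponent is largest at a point with $|y|\le2L^{-j}$. Within a distance $L^{-j}/(\mathcal Ng_j)$ of that point it changes by $O(1)$. Now $\ell L^{-j}\asymp g_j^{-5/16}$ and $\mathcal Ng_j\asymp g_j^{-1/4}$, so

$$c\,g_j^{-n/16}\le\mathcal Z_\ell(h)\,e^{-\ell^4[a_j+P_j(h)]}\le C\rho^ng_j^{-5n/16}.$$

For small $g_*$ this implies (25) and completes the induction. ∎

## 6. The infinite-volume limit

Put $s_*=\epsilon/4$. Given $s$ as in the Theorem, choose $j$ with $s_*/L<L^js\le s_*$. By (23),

$$g_j=Z^2G\,[1+O(G\ln G^{-1})],\qquad r_j=Zr\,[1+O(G\ln G^{-1})]. \tag{34}$$

Since $|r|\le Gs^2$, the scale $j$ is admissible. By (26), on the ball $|h|\le g_jL^{-3j}$,

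$$p(h)-p(0)=P_j(h)-P_j(0)+O(\sigma_jg_j^{5/4}L^{-4j}). \tag{35}$$

On the boundary of this ball, a trial point of length $L^{-j}$ shows that $P_j(h)-P_j(0)\ge\frac12g_jL^{-4j}$.

Let $\phi\le3s$ and $y=Z^{-1/2}\phi$, so that $|y|\le\frac14L^{-j}$. The concave functions $h\cdot y-p(h)+p(0)$ and $h\cdot y-P_j(h)+P_j(0)$ vanish at $h=0$ and are negative on the boundary. Both therefore attain their suprema inside the ball, and these suprema differ by at most the error in (35).

The first supremum is $V_{\rm eff}(\phi)$. The second is the normalized convex envelope of $U_j$, namely $\int_0^{|y|}\max(0,r_ju+g_ju^3)\,du$. With (34) this proves (5), for $\phi\le3s$.

The one-sided derivatives of a convex function lie between its backward and forward difference quotients. The main term of (5) has second derivative $O(Gs^2)$. Taking the step $G^{1/10}s$ gives (6).

## 7. Spontaneous symmetry breaking

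Now let $r=-Gs^2$. By (6), $J(\phi)>0$ at $\phi=s(1+CG^{1/10})$, which gives the upper bound in (7). The lower bound needs a separate argument, since an approximate formula cannot show that $V_{\rm eff}$ is exactly flat.

Take $h=0$, $\ell=\ell_j$, $y_0=(-r_j/g_j)^{1/2}\asymp L^{-j}$ and $\delta=g_j^{1/10}$. For $|y|\le(1-\delta)y_0$,

$$\ell^4[U_j(y)-\min U_j]=\tfrac14\ell^4g_j(y_0^2-|y|^2)^2\ge c\,\delta^2\mathcal Ng_j\ge c\,g_j^{-1/20}.$$

By (31), the probability that $\psi\in S$ and $|y|\le(1-\delta)y_0$ is smaller than any fixed power of $g_j$. So is the probability that $|\bar\xi|>\delta y_0$, because at $h=0$ the variable $\bar\xi$ is a centred Gaussian of variance $O(L^{-2j}/\mathcal N)$. Since $\bar\varphi=y+\bar\xi$, Eq. (30) yields

$$\mathbb P_\ell\big(|\bar\varphi|\le(1-2\delta)y_0\big)\le2g_j^{18n}.$$

By (26), the exponential factor in (13) is at most $g_j^{-16n}$. Hence for every multiple $\ell'$ of $\ell$,

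$$\mathbb P_{\ell'}\big(|\varphi_D|\le(1-2\delta)y_0\big)\le(2g_j^{2n})^{1/16}\le\tfrac14.$$

The second-order term of (12) is the infrared bound, and it gives

$$\limsup_{\ell'\to\infty}\,\langle|\varphi_D-\bar\varphi|^2\rangle_{\ell'}\le\frac{n}{Z|D|^2}\sum_{x,x'\in D}(-\Delta)^{-1}(x-x')\le C\ell^{-2}\le Cg_j^{5/8}y_0^2.$$

This is much smaller than $\delta^2y_0^2$. So for large $\ell'$ we have $|\bar\varphi|\ge(1-3\delta)y_0$ with probability at least $\frac12$.

By O(n) symmetry, the first component of $\bar\varphi$ then exceeds $(1-4\delta)y_0$ with a probability bounded below independently of $\ell'$. It follows that $p(h)-p(0)\ge(1-4\delta)y_0|h|$ for all $h$, so $v_B\ge Z^{1/2}(1-4\delta)y_0$. With (34) this gives the lower bound in (7), and the Theorem is proved. ∎

## 8. The field renormalization and the Higgs mass

Take $n=1$ in this section. By Griffiths' inequalities $v_B$ is non-increasing in $m_B^2$. Hence any sequence of theories with $g\le g_*$ and $0<v_B\to0$ is eventually described by (7), with $s\to0$ and so $G\to0$. This includes the continuum limit of [1], in which $v_B\to0$ in lattice units.

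Consider the infinite-volume state obtained as $J\downarrow0$. Let $m_h$ be its mass gap and $\chi=\sum_x\langle\Phi_0;\Phi_x\rangle$. We may assume $m_h>0$. The connected correlation at zero spatial momentum has the spectral form $\int u^{|t|}d\varrho(u)$, with $\varrho$ a positive measure on $[0,e^{-m_h}]$.

We combine this with the infrared bound, as in [21]. At momentum $(\pi,0,0,0)$ that bound reads $\int\frac{1-u}{1+u}\,d\varrho\le\frac14$. Thus

$$\chi=\int\frac{1+u}{1-u}\,d\varrho\le\tfrac14\coth^2\frac{m_h}2\le\frac1{m_h^2}+\frac14. \tag{36}$$

The normalization condition of [1] is $Z_\phi=m_h^2\chi$, with $v_R^2=v_B^2/Z_\phi$. So $Z_\phi\le1+m_h^2/4$, and $Z_\phi$ cannot diverge.

The Theorem supplies the needed lower bound on $\chi$. By the GHS inequality [22], the connected two-point function decreases with $J$, so $\chi\ge(\phi-v_B)/J(\phi)$ for $\phi>v_B$. Take $\phi=s(1+G^{1/20})$. Then (6) and (7) give $\chi^{-1}\le2Gv_B^2[1+O(G^{1/20})]$. With (36),

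$$\frac{m_h^2}{v_B^2},\ \ \frac{m_h^2}{v_R^2}\ \le\ 2G\,[1+O(G^{1/20})]\ \le\ \frac{32\pi^2\,[1+o(1)]}{9Z^2\ln v_B^{-2}}. \tag{37}$$

This is the triviality bound of [4] for the weakly coupled theory, with the predicted leading coefficient up to a factor $1+O(g)$. It excludes the first relation in (1) for every $\zeta>0$.

## 9. The lattice test

Let $n$ be arbitrary again, and let $s\to0$ with $r=-Gs^2$. We use (7), and apply (6) with $s$ replaced by a fixed multiple of itself, which changes $G$ and $r$ by factors $1+O(G)$. Uniformly on bounded intervals of $x\ge1$,

$$\frac{J(xv_B)}{Gv_B^3}=x(x^2-1)+O(G^{1/10})=2(x-1)+3(x-1)^2+(x-1)^3+O(G^{1/10}). \tag{38}$$

In [1] the ratio $\mathcal R$ is extracted by fitting $J$ to a cubic in $\phi-v_B$ without constant term, using data with $\phi>v_B$. By (38), a least-squares fit at three or more fixed values of $x>1$ returns

$$\mathcal R=\frac{6^2}{2\cdot6}+O(G^{1/10})=3+O(G^{1/10}). \tag{39}$$

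The formula in (1) is less than 3 for every $0<\zeta\le2$. Moreover $v_B$ tends to zero continuously by (7), so the first-order transition at $\zeta=2$ does not occur.

For $n=1$ the derivatives themselves converge. By the Lee–Yang theorem [22], the function $u\mapsto p'(Gv_B^3u)/v_B$, with $p$ a function of $J$, is analytic with positive real part for ${\rm Re}\,u>0$. By (38) it converges on the positive axis. Vitali's theorem then gives convergence of all its derivatives. The ratio $\mathcal R$ evaluated at $\phi=xv_B$ therefore tends to $6x^2/(3x^2-1)$ for each $x>1$, and this tends to 3 as $x\downarrow1$.

One can also see where the one-loop formula fails. For $n=1$, expanding $\frac14G(\phi)\phi^4$ to second order in $g$ produces the one-loop term $\lambda_B^2\phi^4\ln\phi^2/256\pi^2$. The minimum used in [1] lies where $bg\ln\phi^{-2}\approx1$, which is where this truncated coupling passes through zero. The true coupling there is $G\approx g/2$.

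## 10. Conclusions

At weak bare coupling, the effective potential of O(n) $(\lambda\Phi^4)_4$ theory near the critical point is given by (5), and the vacuum value obeys (8). These results hold both at fixed $\lambda_B$ and when $\lambda_B$ vanishes with the lattice spacing. They confirm the predictions of [3,4] and rule out the continuum limit (1).

Several questions remain open. We do not treat large bare couplings, such as the Ising limit. We prove only an upper bound on $m_h$, and only for $n=1$. We also do not control the derivatives of $J$ exactly at $v_B$ before the cutoff is removed.

## Appendix: The flow near the critical trajectory

The linearization below follows [10,18], and the comparison with the critical flow follows the strategy of Hara and Tasaki [9].

**The critical flow.** From (19), $1/g_{j+1}=1/g_j+\beta_j+O(g_j)$. By (16), $\hat w_j=O(L^{2j})$, and $\hat k^2\hat w_j=1+O(1/(L^{2j}\hat k^2))$ for $|k|>L^{-j}$. Hence

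$$\sum_{i<j}\beta_i=(n+8)\int\frac{d^4k}{(2\pi)^4}\,\hat w_j(k)^2=b\ln L^{2j}+O(1).$$

Since $g_j\asymp g_0/(1+g_0j)$, we have $\sum_{i<j}g_i=O(\sigma_j)$ and $\sum_{i\ge j}g_i^2=O(g_j)$. This proves (23).

Divide the $\mu$ equation by $L^{2(j+1)}$ and sum from $j$ to infinity. Using $g_i=g_j+O((i-j)g_j^2)$, we get

$$L^{-2j}\mu_j=-(n+2)g_j\sum_{i>j}C_i(0)+O(g_j^2L^{-2j}). \tag{A1}$$

**The linearized flow.** Let primes denote derivatives with respect to $\nu_0$ at $\nu_0^c$, and let $\Pi_j=L^{2j}\prod_{i<j}(1-\gamma\beta_ig_i)$. Assume inductively that $|g_i'|,|z_i'|,|\mu_i'|\le2\Pi_i$ for $i\le j$. Then (19) and (20) give

$$\|K'_{j+1}\|\le\|K_j'\|+Cg_j^2\Pi_j,$$

$$|g'_{j+1}|+|z'_{j+1}|\le2(|g_j'|+|z_j'|)+C\|K_j'\|+Cg_j^2\Pi_j.$$

The quantity $g_j^2\Pi_j$ grows by a factor of at least $L^2/2$ per step. So $K_j'$, $g_j'$ and $z_j'$ are all $O(g_j^2\Pi_j)$. The $\mu$ equation now gives $\mu'_{j+1}/\Pi_{j+1}=\mu_j'/\Pi_j+O(g_j^2)$. This closes the induction, because $\sum g_j^2=O(g_0)$.

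Also $1-\gamma\beta_jg_j=(g_{j+1}/g_j)^\gamma[1+O(g_j^2)]$. Therefore

$$\mu_j'=c_0L^{2j}(g_j/g_0)^\gamma\,[1+O(g_j)],\qquad c_0=1+O(g_0), \tag{A2}$$

which defines $c_0$.

**The full flow.** Let $t_j=L^{2j}r_j$. Let $e_j$ be the difference between the trajectory started at $\nu_0^c+Z\tau$ and its linear approximation, so that $e_0=0$. Use the norm $\max(|\mu|,\omega|\mathsf g|,\omega|\mathsf z|,\omega^2\|K\|)$. For a large constant $\omega$ and small $g_*$, Eqs. (19) and (20) show that the linearized step has norm at most $2L^2$.

Suppose that $\|e_j\|\le Mg_jt_j^2$ and $|t_j|\le\epsilon g_j$, with $M\epsilon\le1$. The deviations from the critical trajectory are then $O(|t_j|)$ in $\mu$ and $O(g_j^2|t_j|)$ in $\mathsf g$, $\mathsf z$ and $K$, with constants independent of $M$. For small $\epsilon$, the segment joining the two trajectories at scale $j$ lies in the domain, by (R3).

Every quadratic term in (19) contains a factor $\mathsf g$. Together with (20), this bounds the second-order Taylor remainder by $Cg_jt_j^2$. Thus

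$$\|e_{j+1}\|\le(2L^2M+C)\,g_jt_j^2\le Mg_{j+1}t_{j+1}^2$$

for a suitable constant $M$, because $g_jt_j^2$ grows by at least $L^4/2$ per step. We fix $M$ first and then $\epsilon$.

At every admissible scale the trajectory therefore lies in the domain, and by (A2) it has $\mu=\mu_j+t_j+O(g_j^2)$. Undoing the change of coordinates alters each coordinate by $O(g_j^2)$. With (A1), this proves (24).
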